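\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathrm M}
\newcommand{\cM}{\mathcal M}
\newcommand{\B}{\mathsf B}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\begin{document}
\title{Maximal subspace averages beyond $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p$ bounds with $p>2$ for single scale maximal averages along $N$ arbitrary subspaces of $\R^n$ of codimension $k$. The power of $N$ that is saved over the trivial bound is conjectured to be proportional to $(p-1)/k$, and this is known for $p\le2$. We obtain the conjectured saving, up to a factor tending to $1$ as $k\to\infty$, for all $p\le k^{1/6-o(1)}$.

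For segments in $\delta$-separated directions we obtain the exact exponent in the same range. For the lattice net we obtain it whenever $n\ge7$ and $p(p-1)\le n-1$.

The proofs use a convex potential whose Hessian changes slowly along segments, together with an information inequality satisfied by nearly extremal examples.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a finite subset of the Grassmannian $\mathrm{Gr}(d,n)$, let $k=n-d$, and put
\[
\M_\Sigma f(x)=\max_{\sigma\in\Sigma}\int_{\sigma\cap\{|y|\le1\}}|f(x-y)|\,d\mathcal L^d(y),\qquad x\in\R^n.
\]
These averages are \emph{thin}: there is no averaging transversally to $\sigma$. The triangle inequality gives $\|\M_\Sigma\|_{L^p}^p\lesssim\#\Sigma$. We define the \emph{saving} $\kappa(p)$ as the supremum of those $\kappa$ for which
\[
\|\M_\Sigma\|_{L^p(\R^n)}^p\lesssim(\#\Sigma)^{1-\kappa}\qquad\text{for all finite }\Sigma\subset\mathrm{Gr}(d,n).
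\]
Di Plinio and Parissis \cite{DP2} proved that $\kappa(2)=1/k$. Their examples show that $\kappa(p)\le(p-1)/k$ for $1<p<k+1$. The expected answer, which is the thin counterpart of their $(d,n)$-Nikodym conjecture, is
\begin{equation}\label{conj}
\kappa(p)=\frac{p-1}{k},\qquad 1\le p\le k+1 .
\end{equation}
For $p>2$, the best bound that we know of in the literature is $\kappa(p)\ge1/k$, by interpolation with $L^\infty$.

\subsection{Thin averages along arbitrary finite sets}
Our first result shows that \eqref{conj} is asymptotically correct in high codimension, in a range of $p$ that grows like a power of $k$.

\begin{theorem}\label{A}
There are absolute constants $c,C>0$ with the following property. Let $k=n-d\ge2$ and $p_k=c\,k^{1/6}(\log k)^{-4/3}$. If $2\le p\le p_k$, then
\[
\frac{p-1}{k+Cp^2\sqrt k\,\log^4k}\le\kappa(p)\le\frac{p-1}{k}.
\]
\end{theorem}

Throughout this range the ratio of the two bounds is $1-O(k^{-1/6}\log^{4/3}k)$. In particular $k\,\kappa(p)\to p-1$ as $k\to\infty$ for every fixed $p\ge2$. For $k$ large and $p\ge p_k$, interpolation gives a saving of order $k^{-5/6}(\log k)^{-4/3}$ in place of $k^{-1}$.

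\subsection{Sharp bounds for separated directions}
Now let $d=1$ and regard $\Sigma$ as a subset of $\mathbb S^{n-1}$. For separated sets we reach the exact exponent.

\begin{theorem}\label{B}
Let $0<\delta\le1/2$, let $\Sigma\subset\mathbb S^{n-1}$ be $\delta$-separated, and let $\eps>0$.
\begin{itemize}
\item[(i)] Let $0<\gamma\le1$, and suppose that $|v_1\wedge\dots\wedge v_j|\ge\gamma$ whenever $v_1,\dots,v_j\in\Sigma$ are linearly independent. If $n\ge7$, $p\ge1$ and $p(p-1)\le n-1$, then
\[
\|\M_\Sigma\|_{L^p(\R^n)}\lesssim_{n,\eps}(\delta\gamma)^{-\eps}\,\delta^{-\frac{n-p}{p}}.
\]
\item[(ii)] If $p_{n-1}\ge3$ and $1\le p\le p_{n-1}$, then with no further assumption on $\Sigma$,
\[
\|\M_\Sigma\|_{L^p(\R^n)}\lesssim_{n,\eps}\delta^{-\frac{n-p}{p}-\eps}.
\]
\end{itemize}
\end{theorem}

For maximal $\delta$-nets the exponent $(n-p)/p$ cannot be lowered, as one sees by testing on a ball of radius $2\delta$. Part (i) allows arbitrarily many exact linear dependences. It applies to the lattice net $\{a/|a|:a\in\mathbb Z^n,\ \|a\|_\infty=K\}$, for which $\delta\sim K^{-1}$ and $\gamma\gtrsim K^{-n}$. There it gives the sharp exponent for $p\le3$ when $n=7$, for $p\le4$ when $n=13$, and for $p\le\sqrt n$ for all $n\ge7$.

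We do not prove the full conjecture \eqref{conj}. In particular we do not reach the critical exponent $p=k+1$. Theorem \ref{A} and Theorem \ref{B}(ii) have content only when the codimension is large.

\subsection{Motivation and background}
In the plane, the single scale problem for arbitrary directions was solved by Katz \cite{Katz}. In higher dimensions the known results concern $L^2$. Demeter \cite{Dem} treated $\R^3$, and Di Plinio and Parissis treated all dimensions \cite{DP1} and all subspaces \cite{DP2}. For averages over all lengths, Kim \cite{Kim} treated $\delta$-nets, and \cite{DP3} treats arbitrary directions in $\R^3$. See \cite{DP4} for a survey.

The corresponding problem for $\delta$-tubes has recently seen great progress. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$, and the maximal conjecture in $\R^3$ is proved in \cite{OAI}. The preprint \cite{Lu} gives a bound for the Nikodym maximal function on $L^n(\R^n)$, polylogarithmic in $1/\delta$, in every dimension. These results do not settle the thin problem, even for the lattice net. Their constants depend on the finest scale at which $f$ varies, and for thin averages this scale is not controlled by $\#\Sigma$ or by the separation of $\Sigma$. We use none of them.

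\subsection{Methodology}
Suppose that many segments spend a fraction $\lambda$ of their length in a small set $F$. We attach to $F$ a convex function whose Hessian $H$ has large determinant on $F$ but is small in the directions of the segments. The use of the Monge--Amp\`ere equation for this purpose goes back to Serre's compensated integrability \cite{Serre}. It is applied to multilinear Kakeya inequalities in \cite{KBL} and in the work of Brazitikos and Carbery described there. It is a convex analogue of Guth's visibility \cite{Guth}, and it expresses the planiness of Katz, {\L}aba and Tao \cite{KLT}.

What we add is a two-point inequality, Lemma \ref{l:pot}(iii). It says that $H$ takes comparable values at two points of a typical segment, with constants that involve no thickness. Therefore a very large eigenvalue of $H$ defines a subspace that persists along segments. For separated directions we exclude this by a broad-narrow induction in the manner of Bourgain and Guth \cite{BG}.

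For arbitrary directions such an induction loses a constant factor too many times. We work instead with a near maximizer of the entropic form of the inequality (compare \cite{CCE}), and compare it with its conditional laws, as is done in \cite{GGMT}. The outcome is a strong data processing inequality, in the sense of \cite{AG}. Once the directions are in radial isotropic position \cite{Barthe,Forster}, this inequality limits both the number and the size of the large eigenvalues.

\subsection{Notation}
Implicit constants depend on $n$, $p$, and on $\eps$ when it is present. For a positive definite matrix $H$, the eigenvalues are $\mu_1\ge\mu_2\ge\cdots$, and $\Pi_i$ is the orthogonal projection onto the span of the first $i$ eigenvectors, chosen measurably. We write $\hat w=w/|w|$. Differential entropy, Shannon entropy and mutual information are denoted by $h$, $\Ent$ and $I$. We use the variational inequality
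\begin{equation}\label{DV}
I(Y;Z)\ge\E\,\phi(Y,Z)-\log\E\, e^{\phi(Y^*,Z)},
\end{equation}
where $\phi$ is bounded and $Y^*$ is a copy of $Y$ independent of $Z$.

\subsection{Structure of the article}
Section \ref{s2} reduces the problem to segments, and Section \ref{s3} constructs the potential. Section \ref{s4} selects a nearly extremal distribution, which is used in Section \ref{s5} to prove Theorem \ref{A}. Section \ref{s6} proves Theorem \ref{B}. Part (i) of that theorem needs only Sections \ref{s2} and \ref{s3}.

\section{Segments, slices and configurations}\label{s2}
For a finite set $W\subset\R^n\setminus\{0\}$ let
\[
\cM_Wf(x)=\max_{w\in W}\int_0^1|f(x+tw)|\,dt .
\]
Let $\B(W)=\B_p(W)$ be the least constant such that
\[
\lambda^p\,|\{\cM_W\ind_F>\lambda\}|\le\B(W)\,|F|
\]
for all $\lambda\in(0,1)$ and all bounded open sets $F$. By outer regularity the same bound holds for bounded measurable $F$. Large balls show that $\B(W)\ge1$. Both $\B(W)$ and $\|\cM_W\|_{L^p}$ are invariant under invertible linear maps. If $W$ lies in a subspace, Fubini's theorem bounds them by their values in that subspace.

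The first lemma is the interpolation argument of Str\"omberg \cite{Str}.

\begin{lemma}\label{l:int}
If $p\ge2$, $N\ge2$ and $\#W\le N$, then $\|\cM_W\|_{L^p}^p\lesssim(\log N)^{p+1}\B(W)$.
\end{lemma}
\begin{proof}
Let $f\ge0$ be continuous with compact support, and let $J=\lceil\log_2N\rceil$. For $u>0$,
\[
f\le u+\sum_{j=0}^{J-1}2^{j+1}u\,\ind_{\{f>2^ju\}}+f\ind_{\{f>Nu\}}.
\]
Since $\|\cM_W\|_{L^1}\le N$,
\[
|\{\cM_Wf>3u\}|\le\B(W)\sum_{j=0}^{J-1}(2^{j+1}J)^p|\{f>2^ju\}|+\frac Nu\int_{\{f>Nu\}}f .
\]
Integrate against $u^{p-1}du$. The last term contributes $O(N^{2-p}\|f\|_p^p)$.
\end{proof}

\begin{lemma}\label{l:slice}
If $\Sigma\subset\mathrm{Gr}(d,n)$ and $\#\Sigma\le N$, then
\[
\|\M_\Sigma\|_{L^p(\R^n)}\lesssim\sup\{\|\cM_W\|_{L^p(\R^{k+1})}:W\subset\R^{k+1}\setminus\{0\},\ \#W\le N\}.
\]
\end{lemma}
\begin{proof}
Split $\Sigma$ into $O(1)$ parts and permute the coordinates. We may then assume that each $\sigma$ is the graph of a linear map $A_\sigma:\R^d\to\R^k$ of norm $O(1)$. Polar coordinates in $\R^d$ give
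\[
\M_\Sigma f\lesssim\int_{\mathbb S^{d-1}}\cM_{W_\omega}f\,d\omega,\qquad W_\omega=\{(\omega,A_\sigma\omega):\sigma\in\Sigma\}.
\]
The set $W_\omega$ lies in the $(k+1)$-dimensional space $\R\omega\times\R^k$. Now apply Minkowski's inequality.
\end{proof}

\subsection{Configurations}
A \emph{configuration} consists of a set $W$ with $\#W=N$, a bounded open set $F$, and a number $\lambda\in(0,1)$ such that $E=\{\cM_W\ind_F>\lambda\}$ is nonempty. The set $E$ is bounded and open. For $x\in E$ we choose measurably a vector $w(x)\in W$ and a set
\[
\mathcal T(x)\subset\{t\in[0,1]:x+tw(x)\in F\},\qquad|\mathcal T(x)|=\lambda .
\]
Let $X$ be a random point of $E$. Given $X$, let $T,T'$ be independent and uniform in $\mathcal T(X)$, and put
\[
V=w(X),\qquad Z=X+TV,\qquad Z'=X+T'V .
\]
We write $\P_0$ and $\E_0$ when $X$ is uniform on $E$. For $w\in W$ and $\phi\ge0$, translation invariance gives
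\begin{equation}\label{one}
\E_0\big[\ind_{\{V=w\}}\phi(Z)\big]\le\frac1{\lambda|E|}\int_F\phi .
\end{equation}
In particular $\P_0(V=w)\le|F|/(\lambda|E|)$ and $\lambda|E|\le N|F|$.

\section{A convex potential}\label{s3}
We use the following standard facts; see \cite[Chapters 2 and 4]{Vil}. A convex function $U$ on $\R^n$ has a second order Taylor expansion almost everywhere. Its Hessian $D^2U$ is the absolutely continuous part of the distributional Hessian, and
\[
\int_A\det D^2U\le|\partial U(A)|\qquad\text{for Borel sets }A .
\]
Next, let $G$ be a bounded set, let $\theta>0$, and let $B$ be a ball of volume $|G|/\theta$. By the theorems of Brenier and McCann there is a convex function $\varphi$ on $\R^n$, with $\nabla\varphi\in\overline B$, such that $\det D^2\varphi=1/\theta$ almost everywhere on $G$.

\begin{lemma}\label{l:pot}
Let $F\subset\R^n$ be bounded and open, and let $0<\theta<1$. There are an open set $\Omega\supset F$ with $|\Omega|\lesssim|F|/\theta$ and a measurable field of symmetric matrices $H\ge\Id$ such that:
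\begin{itemize}
\item[(i)] $\det H\ge1/\theta$ almost everywhere on $F$;
\item[(ii)] for every $w\in\R^n$ and almost every $x\notin\Omega$,
\[
\int_0^1\langle H(x+tw)w,w\rangle\,dt\lesssim|w|^2;
\]
\item[(iii)] for every $y\in\R^n$,
\[
\int_F\det\big(H(z)+H(z+y)\big)\,dz\lesssim|F|/\theta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the open cubes in which $F$ has density greater than $\theta$. It is bounded and contains $F$, and $|\Omega|\lesssim|F|/\theta$ by the Hardy--Littlewood theorem. Each Whitney cube $Q$ of $\Omega$ lies in a cube of comparable size that meets $\Omega^c$. Hence $|F\cap Q|\lesssim\theta|Q|$.

Let $\ell_Q$ be the sidelength of $Q$. Take a convex function $\varphi_Q$, vanishing at the center of $Q$, with $|\nabla\varphi_Q|\lesssim\ell_Q$ and $\det D^2\varphi_Q=1/\theta$ almost everywhere on $F\cap Q$. Let $0\le\chi_Q\le1$ be the usual smooth cutoffs, equal to $1$ on $Q$ and supported in $\frac98Q$. In the sense of distributions,
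\[
D^2(\chi_Q\varphi_Q)\ge\chi_QD^2\varphi_Q-O(1)\ind_{\frac98Q}\,\Id .
\]
The cubes $\frac98Q$ have bounded overlap. So for a large dimensional constant $a$ the function
\[
U(z)=\tfrac a2|z|^2+\sum_Q\chi_Q(z)\varphi_Q(z)
\]
satisfies $D^2U\ge\Id+\sum_Q\chi_QD^2\varphi_Q$. Indeed, this holds for the finite partial sums, and they converge uniformly. Thus $U$ is strictly convex. Put $H=D^2U$ where this exists and $H=\Id$ elsewhere. Then (i) holds. Moreover
\begin{equation}\label{near}
\big|U(z)-\tfrac a2|z|^2\big|\lesssim\operatorname{dist}(z,\Omega^c)^2 .
\end{equation}

For (ii), let $x\notin\Omega$ and $u(t)=U(x+tw)$. By \eqref{near}, $u'(0)=a\langle x,w\rangle$ and $u(2)-u(1)=a\langle x,w\rangle+O(|w|^2)$. For almost every $x$, convexity bounds the integral in (ii) by $u(2)-u(1)-u'(0)$.

For (iii), let $\Psi=U+U(\cdot+y)$ and $A=\Omega\cup(\Omega-y)$. By \eqref{near}, $\nabla\Psi(z)=a(2z+y)$ at every $z\notin A$. Since $\Psi$ is strictly convex, distinct points have disjoint subdifferentials. Hence $\partial\Psi(A)\subset a(2A+y)$, and
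\[
\int_F\det D^2\Psi\le|\partial\Psi(A)|\lesssim|\Omega| .\qedhere
\]
\end{proof}

From now on a prime denotes evaluation at $Z'$, and an unprimed quantity is evaluated at $Z$.

\begin{proposition}\label{p:reg}
Let a configuration be given, and let $R\ge2$ satisfy $|E|>R|F|$. There is a measurable field $H\ge\Id$ such that, with $\P_0$-probability $1-O(1/R)$,
\begin{align}
\det H,\ \det H'&\ge|E|/(R|F|),\label{R1}\\
\langle H\hat V,\hat V\rangle,\ \langle H'\hat V,\hat V\rangle&\le R/\lambda,\label{R2}\\
\det(H+H')&\le N/\lambda^2 .\label{R3}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:pot} with $\theta=R|F|/|E|$. Part (i) gives \eqref{R1} almost surely. We have $\P_0(X\in\Omega)\lesssim1/R$, and part (ii) gives $\E_0[\ind_{\{X\notin\Omega\}}\langle H\hat V,\hat V\rangle]\lesssim1/\lambda$. By part (iii),
\begin{align*}
\E_0\det(H+H')&\le\frac1{\lambda^2|E|}\sum_{w\in W}\int_0^1\!\!\int_0^1\!\!\int_F\det\big(H(z)+H(z+(t'-t)w)\big)\,dz\,dt\,dt'\\
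&\lesssim\frac N{R\lambda^2}.
\end{align*}
Markov's inequality now gives \eqref{R2} and \eqref{R3}.
\end{proof}

We call $(X,T,T')$ \emph{regular} when \eqref{R1}--\eqref{R3} hold. Define $\Delta$ by
\begin{equation}\label{Delta}
e^\Delta=\frac{RN|F|}{\lambda^2|E|}\ge R .
\end{equation}
For a regular triple,
\begin{equation}\label{two}
\det(H+H')\le e^\Delta\min(\det H,\det H').
\end{equation}
Thus $\det(\Id+H^{-1}H')\le e^\Delta$, and likewise with the roles exchanged. Also $\mu_i(H+H')\ge\max(\mu_i,\mu_i')$. It follows that
\begin{equation}\label{lip}
e^{-\Delta}H\le H'\le e^\Delta H,\qquad\sum_i|\log\mu_i-\log\mu_i'|\le2\Delta .
\end{equation}

\section{Nearly extremal distributions}\label{s4}
Let $\alpha=\alpha(n,p)\le1$ be the infimum of the exponents $a\ge0$ such that $\|\cM_W\|_{L^p(\R^n)}^p\lesssim(\#W)^a$ for all finite $W$. By Lemma \ref{l:slice}, the lower bound in Theorem \ref{A} follows from the next proposition in dimension $k+1$. The upper bound is due to \cite{DP2}.

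\begin{proposition}\label{p:main}
There is an absolute constant $C_0$ such that the following holds. Let $n\ge3$, $p\ge2$ and $m=C_0p^2\sqrt n\log^4n$. If $(m+1)p\le n$, then
\[
\alpha\le1-\frac{p-1}{n-1+m}.
\]
\end{proposition}

The proof occupies this section and the next. In both, $C$ denotes absolute constants. Put $\kappa=1-\alpha$. We may assume that $\kappa\le(p-1)/(n-1)$, so that
\begin{equation}\label{kap}
\kappa n\le p,\qquad\alpha\ge1/2 .
\end{equation}

Let $\eta>0$ be small. By Lemma \ref{l:int} there are configurations with arbitrarily large $N$ and
\begin{equation}\label{ext}
\lambda^p|E|\ge N^{\alpha-\eta^3}|F| .
\end{equation}
We may assume that any $n$ vectors of $W$ are linearly independent. Indeed $F$ is open, so by Fatou's lemma $|E|$ is lower semicontinuous under perturbation of $W$. We fix such a configuration, with $N$ sufficiently large in terms of $\eta,n,p$, and put $R=N^\eta$. The symbol $o(1)$ refers to $\eta\to0$ with $n$ and $p$ fixed.

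Let $g$ be a bounded probability density on $E$, and let $X$ have density $g$. Then $Z$ has a bounded density on $F$, so all entropies below are finite. Define
\[
\Phi(g)=h(X)-h(Z)-\alpha\,\Ent(V).
\]

\begin{lemma}\label{l:up}
For every such $g$, $\ \Phi(g)\le p\log(1/\lambda)+2\eta^3\log N$.
\end{lemma}

\begin{proof}
Suppose first that $V$ takes values in $W'\subset W$. Let $f$ be the $p$-th root of the density of $Z$, so that $\|f\|_p=1$. Then $\cM_{W'}f(X)\ge\lambda\,\E[f(Z)\mid X]$. Two applications of Jensen's inequality give
\[
h(X)-h(Z)-p\log\frac1\lambda\le\E\log\frac{(\cM_{W'}f(X))^p}{g(X)}\le\log\|\cM_{W'}\|_{L^p}^p .
\]
The right side is at most $(\alpha+\eta^3)\log\#W'+O_\eta(1)$.

In general let $q_w=\P(V=w)$ and $J=\min(\lfloor\log_2(1/q_V)\rfloor,\lceil\log_2N\rceil)$. On $\{J=j\}$ the variable $V$ takes at most $2^{j+1}$ values, and $\E J\cdot\log2\le\Ent(V)\le\log N$. Apply the preceding bound conditionally on $J$. The lemma follows from $h(X)\le h(X\mid J)+\Ent(J)$, $h(Z)\ge h(Z\mid J)$ and $\Ent(J)\le\log(2+\log_2N)$.
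\end{proof}

Choose $g$ for which $\Phi(g)+\eta h(X)$ is within $\eta$ of its supremum. From now on $\P$ and $\E$ refer to this $g$.

\begin{lemma}\label{l:dp}
The distribution $\P$ has the following properties.
\begin{itemize}
\item[(i)] If an event defined by $(X,T,T')$ has $\P_0$-probability at most $N^{-\eta/2}$, then it has $\P$-probability at most $7\eta$.
\item[(ii)] Let $Y$ be conditionally independent of $T$ given $X$. Suppose that $Y$ takes finitely many values, or that $Y$ is a function of $V$ plus independent Gaussian noise. Then
\begin{equation}\label{S}
I(Y;Z)+\alpha I(Y;V)\le(1+\eta)I(Y;X)+\eta .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For the uniform density, \eqref{ext} gives
\[
\Phi\ge\log(|E|/|F|)-\alpha\log N\ge p\log(1/\lambda)-\eta^3\log N .
\]
By Lemma \ref{l:up} and the choice of $g$, the relative entropy of $\P$ with respect to $\P_0$ is
\[
\log|E|-h(X)\le3\eta^2\log N+1 .
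\]
For any event $A$, the quantity $\P(A)\log(1/\P_0(A))$ exceeds this relative entropy by at most $\log2$. This proves (i).

In (ii), conditioning on $Y=y$ replaces $g$ by another bounded density and leaves the law of $T$ given $X$ unchanged. For that density the functional $\Phi+\eta h(X)$ is at most its supremum. Averaging in $y$ gives \eqref{S}.
\end{proof}

\subsection{Radial isotropic position}
We use the theorem of Barthe and Forster \cite{Barthe,Forster}; see also \cite{AKS}. Let $W\subset\R^n$ be finite, with any $n$ of its vectors independent, and let $(q_w)$ be a probability vector with $\max q_w<1/n$. Then there is $A\in\mathrm{GL}_n(\R)$ such that
\[
\sum_{w\in W}q_w\,\frac{Aw\otimes Aw}{|Aw|^2}=\frac1n\,\Id .
\]
By \eqref{one}, \eqref{kap} and \eqref{ext}, $\P_0(V=w)\le N^{-1/4}$. So Lemma \ref{l:dp}(i) gives $\P(V=w)<1/n$, and the theorem applies to the law of $V$. We apply $A$ to the whole configuration. This preserves \eqref{ext} and Lemma \ref{l:dp}. We may therefore assume that
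\begin{equation}\label{iso}
\E|\Pi\hat V|^2=i/n\qquad\text{for every fixed orthogonal projection }\Pi\text{ of rank }i .
\end{equation}

Finally, let $H$ be given by Proposition \ref{p:reg} for the transformed configuration. By Lemma \ref{l:dp}(i), the triple $(X,T,T')$ is regular with $\P$-probability $1-o(1)$.

\section{Bounds for arbitrary sets of subspaces}\label{s5}
Put $b=R^2/\lambda$, and let $r(z)$ be the number of eigenvalues of $H(z)$ that exceed $b$. For a regular triple, \eqref{R2} gives
\begin{equation}\label{perp}
|\Pi_i\hat V|^2\le1/R\qquad\text{for }i\le r(Z),
\end{equation}
and the same holds at $Z'$. We apply \eqref{S} twice. The first application shows that there are few large eigenvalues.

\begin{lemma}\label{l:rank}
Let $j=\lceil C_1p^2\log^3n\rceil$, where $C_1$ is a large absolute constant. Then $\P(r(Z)\ge j)\le\frac14+o(1)$.
\end{lemma}

\begin{proof}
If $C_0\ge2C_1$, the hypothesis of Proposition \ref{p:main} gives $\log n\le j\le\sqrt n$. Let $\tau=14\sqrt{j\log n}$. For a chi-square variable with $j$ degrees of freedom,
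\begin{equation}\label{chi}
\P(\chi_j^2\ge j+\tau/2)\le n^{-2},\qquad\P(\chi_j^2\ge j-\tau)\ge1/2 .
\end{equation}
The second bound is Chebyshev's inequality. The first is the case $x=2\log n$ of the bound $\P(\chi_j^2\ge j+2\sqrt{jx}+2x)\le e^{-x}$ from \cite{LM}.

Fix $u\in[\frac1{2n},1]$ and put $t=2\tau/u$. Let $Y=G+\sqrt t\,\hat V$, where $G$ is an independent standard Gaussian vector. Since Gaussians maximize entropy for a given second moment,
\[
I(Y;X)=I(Y;V)\le\tfrac n2\log(1+t/n)\le\tau/u .
\]
Hence \eqref{S} gives
\begin{equation}\label{small}
I(Y;Z)\le\kappa\tau/u+o(1).
\end{equation}

Consider the set
\[
\mathcal A=\{(y,z):r(z)\ge j,\ |\Pi_j(z)y|^2\ge j+\tau\}.
\]
By \eqref{perp} and \eqref{chi}, $\P((Y,Z)\in\mathcal A)\le n^{-2}+o(1)$.

Now let $Y^*=G^*+\sqrt t\,\hat V^*$ be an independent copy of $Y$, and put
\[
\psi(u)=\P\big(r(Z)\ge j,\ |\Pi_j(Z)\hat V^*|^2\ge u\big).
\]
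Condition on values of $Z$ and $V^*$ in this event. With probability at least $1/4$ we have both $|\Pi_jG^*|^2\ge j-\tau$ and $\langle\Pi_jG^*,\Pi_j\hat V^*\rangle\ge0$. In that case $|\Pi_jY^*|^2\ge j-\tau+tu=j+\tau$. Thus $\P((Y^*,Z)\in\mathcal A)\ge\psi(u)/4$.

Inequality \eqref{DV} with $\phi=-\ind_{\mathcal A}$ gives
\[
I(Y;Z)\ge\tfrac12\P((Y^*,Z)\in\mathcal A)-\P((Y,Z)\in\mathcal A).
\]
Together with \eqref{small}, this yields
\[
\psi(u)\le8\kappa\tau/u+8n^{-2}+o(1),
\]
uniformly in $u$. On the other hand, \eqref{iso} gives
\[
\int_{1/(2n)}^1\psi(u)\,du\ge\Big(\frac jn-\frac1{2n}\Big)\P(r(Z)\ge j).
\]
Using $\kappa n\le p$, we conclude that
\[
\P(r(Z)\ge j)\le\frac{Cp\log^{3/2}n}{\sqrt j}+\frac{16}{nj}+o(1).\qedhere
\]
\end{proof}

The second application bounds the gaps between the large eigenvalues. Define
\[
L_i(z)=\min\Big(n,\ \frac1\Delta\log^+\frac{\mu_i(z)}b\Big),\qquad s_i(z)=\big(L_i(z)-L_{i+1}(z)-4\big)_+ ,
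\]
where $1\le i\le n$ in the first formula and $1\le i<n$ in the second.

\begin{lemma}\label{l:gap}
We have $\ \E\sum_{i<n}i\,s_i(Z)^2\le Cn\log n+o(1)$.
\end{lemma}

\begin{proof}
We begin with two properties of regular triples. First, \eqref{lip} gives $\sum_i|L_i-L_i'|\le2$, and so
\begin{equation}\label{ds}
\sum_i(s_i-s_i')^2\le16 .
\end{equation}
Second,
\begin{equation}\label{stab}
s_i'>0\quad\Longrightarrow\quad|\Pi_i'\hat V|^2\le1/R\ \text{ and }\ \|\Pi_i-\Pi_i'\|\le1/R .
\end{equation}
To see this, note that $s_i'>0$ implies $\mu_i'\ge e^{4\Delta}\max(b,\mu_{i+1}')$. The first bound is then \eqref{perp}. If $v$ is a unit vector in the kernel of $\Pi_i'$, then \eqref{lip} gives
\[
e^{-\Delta}\mu_i'|\Pi_iv|^2\le\langle Hv,v\rangle\le e^\Delta\mu_{i+1}' ,
\]
so that $|\Pi_iv|\le e^{-\Delta}\le1/R$. The two projections have equal rank, and the second bound follows.

Fix $i$. Partition the projections of rank $i$ into cells by a cubic grid of mesh $\frac14n^{-3/2}$ in the space of matrices. There are $O_n(1)$ cells, each of diameter at most $\frac14n^{-1/2}$ in operator norm. Choose a projection $P_y$ in each cell $y$. By \eqref{stab} and averaging over translates of the grid, we can arrange that
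\begin{equation}\label{cell}
\P\big(s_i'>0,\ \Pi_i\text{ and }\Pi_i'\text{ lie in different cells}\big)=o(1).
\end{equation}

Let $a=1/(4n^2)$. Given $(X,T,T')$, let $B\in\{0,1\}$ be a random bit that equals $1$ with probability $a(s_i')^2$. Put $Y=0$ if $B=0$, and let $Y$ be the cell of $\Pi_i'$ if $B=1$. Given $X$, the variable $Y$ is independent of $T$. Hence $I(Y;X)-I(Y;Z)=I(Y;X\mid Z)$. Since $I(Y;X)=O_n(1)$ and $\alpha\ge1/2$, inequality \eqref{S} becomes
\begin{equation}\label{S2}
\tfrac12I(Y;V)\le I(Y;X\mid Z)+o(1).
\end{equation}

To bound the left side from below, use \eqref{DV} with
\[
\phi(y,w)=\ind_{\{y\ne0\}}\Big(\frac i{2n}-|P_y\hat w|^2\Big).
\]
We have $e^{-x}\le1-x/2$ on $[0,1]$. So \eqref{iso} gives $\E e^{\phi(y,V)}\le1$ for every fixed $y$. For a regular triple with $B=1$, \eqref{stab} gives $|P_Y\hat V|^2\le1/(4n)$. Therefore
\begin{equation}\label{gain}
I(Y;V)\ge\E\phi(Y,V)\ge\frac{ia}{4n}\,\E s_i^2-o(1).
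\end{equation}

For the right side of \eqref{S2},
\[
I(Y;X\mid Z)\le I(B;X,Z'\mid Z)+\Ent(Y\mid B,Z).
\]
The last term is $o(1)$ by \eqref{cell} and Fano's inequality. The first term is at most the expected relative entropy of the Bernoulli law with parameter $x=a(s_i')^2$ with respect to any Bernoulli law depending only on $Z$. We choose the one with parameter $x_0=a(s_i^2+1/n)$.

Both parameters lie in $[0,\frac12]$, and $x/x_0\le n^3$. The elementary inequality
\[
\rho\log\rho-\rho+1\le C(1+\log^+\rho)(\sqrt\rho-1)^2,
\]
applied to the two outcomes, bounds this relative entropy by $C\log n\,(\sqrt x-\sqrt{x_0})^2$. Hence
\begin{equation}\label{cost}
I(Y;X\mid Z)\le Ca\log n\Big(\E(s_i-s_i')^2+\frac1n\Big)+o(1).
\end{equation}
Combine \eqref{S2}, \eqref{gain} and \eqref{cost}, sum over $i$, and use \eqref{ds}. Irregular triples contribute $o(1)$, because $s_i\le n$.
\end{proof}

\subsection{Proof of Proposition \ref{p:main}}
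By Lemmas \ref{l:rank} and \ref{l:gap}, for small $\eta$ there is a regular triple with
\[
r(Z)<j,\qquad\sum_ii\,s_i^2\le Cn\log n .
\]
At this point $Z$, summation by parts and the Cauchy--Schwarz inequality give
\[
\sum_iL_i=\sum_{i<j}i(L_i-L_{i+1})\le2j^2+j\Big(\sum_ii\,s_i^2\Big)^{1/2}\le Cj\sqrt{n\log n}\le m ,
\]
provided that $C_0$ is large. Since $m<n$, the truncation in the definition of $L_i$ is not active. So \eqref{R1} gives
\begin{equation}\label{final}
\frac{|E|}{R|F|}\le\det H\le b^ne^{m\Delta}.
\end{equation}

Write $|E|/|F|=N^D$ and $\lambda=N^{-\ell}$. By \eqref{Delta} and \eqref{final},
\[
(1+m)D\le(n+2m)\ell+m+o(1).
\]
By \eqref{ext} and \eqref{one},
\[
p\ell+1-\kappa-o(1)\le D\le1+\ell ,
\]
and in particular $\ell\le\kappa/(p-1)+o(1)$. Since $n+2m-(1+m)p\ge0$, these inequalities give
\[
1\le(1+m)\kappa+\big(n+2m-(1+m)p\big)\ell+o(1)\le\kappa\,\frac{n-1+m}{p-1}+o(1).
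\]
Let $\eta\to0$. This proves Proposition \ref{p:main}, and with it Theorem \ref{A}.\qed

\section{Sharp bounds for separated directions}\label{s6}
Put $K=1/\delta$. We split $\Sigma$ according to its largest coordinate, and split each segment at its midpoint. It then suffices to bound $\cM_W$ for $W=\{(1,v):v\in S\}$, where $S\subset[-1,1]^{n-1}$ has separation $\gtrsim\delta$. For $S'\subset S$ we write $\B(S')$ for the constant of the corresponding subset of $W$. We write $|S'|_e$ for the $e$-dimensional volume of the convex hull of $S'$. In this section $C$ denotes constants depending on $n$ and $p$.

\begin{proposition}\label{p:bn}
Let $p\ge3$ and $p(p-1)\le n-1$, and let $R\ge C(\log K)^{2n}$ with $C$ large. If $S'\subset S$ has affine dimension $e\ge1$, then
\[
\B(S')\lesssim R^CK^{n-p}+(\log K)^C\max\big\{\B(S''):S''\subset S',\ |S''|_e\le CR^{-1}|S'|_e\big\}.
\]
\end{proposition}

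\begin{proof}
By John's theorem there is an affine map $\Lambda$ from $\R^e$ onto the affine span of $S'$, such that the convex hull of $\tilde S=\Lambda^{-1}S'$ contains the unit ball and lies in the ball of radius $e$. After a linear change of variables we may work in $\R^{e+1}$, with the vectors $(1,v)$, $v\in\tilde S$.

The linear part of $\Lambda$ has norm $O(1)$, and $S'$ is separated. Hence an ellipsoid with semiaxes $a_1,\dots,a_e$ contains at most
\begin{equation}\label{count}
CK^{n-1}\prod_{i\le e}\min\big(K,\max(1,1/a_i)\big)^{-1}
\end{equation}
points of $\tilde S$.

Take a configuration for these $N\lesssim K^{n-1}$ vectors. We may assume that
\begin{equation}\label{bad}
\lambda^p|E|\ge RK^{n-p}|F| .
\end{equation}
Then $|E|>R|F|$, and $\lambda\gtrsim1/K$ by \eqref{one}. Let $H$ be given by Proposition \ref{p:reg}.

For regular triples, \eqref{R3} shows that all eigenvalues lie in $[1,CK^{n+1}]$. Sorting the points of $F$ by the dyadic sizes of their eigenvalues therefore gives $L\lesssim(\log K)^n$ relevant classes. One class $F_*$ has $\P_0(Z\in F_*)\ge1/(2L)$. By Jensen's inequality, $\P_0(Z,Z'\in F_*)\ge1/(4L^2)$. Hence the event
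\[
\mathcal G=\{\text{the triple is regular and }Z,Z'\in F_*\}
\]
has probability at least $1/(8L^2)$.

Let $\nu_1\ge\dots\ge\nu_{e+1}$ be the powers of two with $\nu_i\le\mu_i<2\nu_i$ on $F_*$. Put $b=R/\lambda$, and let $r$ be the number of $i$ with $\nu_i\ge R^2b$. By \eqref{R2}, $\nu_{e+1}\le b$, so $r\le e$. Also by \eqref{R2}, $|\Pi_i\hat V|\le1/R$ on $\mathcal G$ for $i\le r$.

\emph{The narrow case.} Suppose that everywhere on $\mathcal G$ we have $\|\Pi_i-\Pi_i'\|\le1/R$ for some $i\le r$. Then a single index $i$ serves with probability $\gtrsim L^{-2}$. Partition the projections of rank $i$ by a grid of mesh $C/R$. For a suitable translate of the grid, with probability $\gtrsim L^{-2}$ the event $\mathcal G$ holds and $\Pi_i,\Pi_i'$ lie in the same cell.

For each cell $y$, choose a projection $P_y$ in it and put
\[
F_y=\{z\in F_*:\Pi_i(z)\in y\},\qquad S_y=\{v\in\tilde S:|P_y(1,v)|\le C/R\}.
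\]
Let $\pi_y(x)=\P_0(Z\in F_y\mid X=x)$ if $w(x)\in\{1\}\times S_y$, and let $\pi_y(x)=0$ otherwise. We have shown that $\E_0\sum_y\pi_y(X)^2\gtrsim L^{-2}$. Since $\sum_y\pi_y\le1$, it follows that $\max_y\pi_y\gtrsim L^{-2}$ on a subset of $E$ of measure $\gtrsim L^{-2}|E|$.

At each point of this subset, the maximal function of some $\ind_{F_y}$ along $S_y$ is $\gtrsim\lambda L^{-2}$. The sets $F_y$ are disjoint, so
\[
\lambda^p|E|\lesssim L^{2p+2}\max_y\B(S_y)\,|F| .
\]
Finally, $S_y$ lies in a slab of width $O(1/R)$ in $\R^e$, so $|S_y|_e\lesssim R^{-1}|\tilde S|_e$. This gives the second term in the proposition.

\emph{The broad case.} Otherwise there is a triple in $\mathcal G$ with $\|\Pi_i-\Pi_i'\|>1/R$ for all $i\le r$. The $(i+1)$-st eigenvalue of $\Pi_i+\Pi_i'$ equals $1-\cos\vartheta$, where $\vartheta$ is the largest principal angle between the two ranges. Since $\sin\vartheta=\|\Pi_i-\Pi_i'\|$ and $H+H'\ge\nu_i(\Pi_i+\Pi_i')$, we get
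\[
\mu_{i+1}(H+H')\ge\frac{\nu_i}{2R^2}\qquad(i\le r).
\]
For the remaining indices we use $\mu_i(H+H')\ge\nu_i$. Multiplying these bounds,
\[
\det(H+H')\gtrsim R^{-2r}\,\frac{\nu_1}{\nu_{r+1}}\prod_i\nu_i .
\]
Now \eqref{two} and $\nu_{r+1}<R^2b$ give
\begin{equation}\label{top}
\nu_1\lesssim R^{C}e^\Delta b .
\end{equation}

Next we count directions. For $z\in F_*$, let $S(z)$ be the set of $v\in\tilde S$ such that $w=(1,v)$ satisfies $\langle H(z)\hat w,\hat w\rangle\le b$. Suppose that $S(z)$ is nonempty, and let $w_0$ be one of these vectors $w$. Let $\mu_i^0$ be the eigenvalues of the form $H(z)$ restricted to $\{0\}\times\R^e$. Then $S(z)$ lies in an ellipsoid with semiaxes $C(b/\mu_i^0)^{1/2}$.

Write a vector $\xi\in\R^{e+1}$ as $\xi_0w_0+\xi'$ with $\xi'\in\{0\}\times\R^e$. Then
\[
\langle H\xi,\xi\rangle\lesssim b|\xi|^2+\langle H\xi',\xi'\rangle,\qquad|\xi'|\lesssim|\xi| .
\]
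So $\nu_i\lesssim b+\mu_i^0$ for $i\le e$, by the min-max principle. Moreover \eqref{one} and \eqref{R2} give $\P_0(\mathcal G)\le\max_z\#S(z)\cdot|F|/(\lambda|E|)$. Using \eqref{count}, we obtain
\begin{equation}\label{mult}
\frac{\lambda|E|}{|F|}\lesssim L^2K^{n-1}\prod_{i\le e}\min\Big(K,\max(1,\nu_i/b)^{1/2}\Big)^{-1}.
\end{equation}

We now pass to exponents. Write
\[
|E|/|F|=K^D,\qquad\lambda=K^{-\ell},\qquad\max(1,\nu_i/b)=K^{x_i},
\]
and put $A=n-1+\ell-D$ and $\rho=\log R/\log K$. By \eqref{bad}, $A\le(p-1)(1-\ell)$. So \eqref{Delta} and \eqref{top} give
\[
x_i\le A+\ell+O(\rho)\le p-1+O(\rho).
\]
As $p\ge3$, this implies $x_i\le(p-1)\min(1,x_i/2)+O(\rho)$. By \eqref{mult},
\[
\sum_i\min(1,x_i/2)\le A+O(\rho).
\]
Hence \eqref{R1} yields
\[
D\le n\ell+\sum_ix_i+O(\rho)\le n\ell+(p-1)A+O(\rho),
\]
which is the same as $(n-1)(1-\ell)\le pA+O(\rho)$.

If $\ell\le1$, the hypothesis $p(p-1)\le n-1$ gives $A\ge(p-1)(1-\ell)-O(\rho)$. If $\ell>1$, the same bound follows from $A\ge-O(\rho)$. In either case $D\le n-p+p\ell+O(\rho)$. This says that $\lambda^p|E|\lesssim R^CK^{n-p}|F|$.
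\end{proof}

\subsection{Proof of Theorem \ref{B}}
We have $\|\cM_W\|_{L^1}\lesssim K^{n-1}$, which is the claimed bound at $p=1$. By linearization and interpolation, it suffices to treat the largest $p$ allowed in each part. In both parts this exponent satisfies $p\ge3$ and $p(p-1)\le n-1$, provided that the constant $c$ in Theorem \ref{A} is small. By Lemma \ref{l:int} it is enough to bound $\B(S)$.

For (i), take $R=(K/\gamma)^\eps$. We may assume that $K/\gamma$ is large, since otherwise the trivial bound suffices. By hypothesis, every subset of $S$ of affine dimension $e\ge1$ has $e$-dimensional volume $\gtrsim\gamma$. Each application of Proposition \ref{p:bn} either lowers the affine dimension or divides the volume by at least $R^{1/2}$. After $O(1/\eps)$ applications only single points remain, and for these $\B\le1$. Therefore
\[
\B(S)\lesssim(\log K)^{C/\eps}(K/\gamma)^{C\eps}K^{n-p}.
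\]
Since $\eps$ is arbitrary, (i) follows.

For (ii), take $R=K^\eps$ and apply Proposition \ref{p:bn} until $|S'|_{n-1}\le\delta^{n-1}$. This takes $O(1/\eps)$ steps. At that stage $S'$ lies in a slab of width $O(\delta)$, so $\#S'\lesssim K^{n-2}$. Proposition \ref{p:main} then gives
\[
\B(S')\lesssim K^{(n-2)\left(1-\frac{p-1}{n-1+m}\right)+\eps}\le K^{n-p+\eps}.
\]
The last inequality is equivalent to $(p-2)(m+1)\le n-2$, which holds because $(m+1)p\le n$. This proves (ii).\qed

\end{document}
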